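\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\B}{\mathcal{B}^\infty}
\newcommand{\p}{\partial}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}

\begin{document}

\title[A ray transform criterion]{A sharp ray transform criterion for the well-posedness of the Schr\"odinger equation in a complex magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Cauchy problem for $i\p_t+\Delta+b\cdot\nabla+c$ in $\R^n$, $n\geq2$, with smooth bounded complex coefficients. Takeuchi proposed that it is well posed in $L^2$ exactly when the integrals of $\re b$ over segments are bounded. Mizohata proved this criterion when the derivatives of $b$ of all orders are absolutely integrable along lines. We determine how many derivatives are needed. In every dimension, the criterion holds as soon as the first and second derivatives of $b$ have bounded integrals over segments, with no absolute values. The first derivatives alone are not enough.\\
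{\bf Keywords:} Schr\"odinger equation, Takeuchi--Mizohata condition, ray transform, geometrical optics.
\end{abstract}

\maketitle

\section{Introduction and main results}

We are concerned with the following question: can the integrals of a magnetic potential along straight lines decide whether the Schr\"odinger equation is solvable in $L^2$? Let $\B$ be the space of smooth complex functions on $\R^n$ that are bounded together with all their derivatives. Given a $1$-form $b=b_jdx^j$ with coefficients in $\B$, and $c\in\B$, we consider
\begin{equation}\label{1.1}
\left\{\begin{array}{ll}
Pu:=(i\p_t+\Delta+b\cdot\nabla+c)u=F & \text{in }(-T,T)\times\R^n,\\
u(0,\cdot)=u_0 & \text{in }\R^n.
\end{array}\right.
\end{equation}
This is the magnetic Schr\"odinger equation with potential $A=ib/2$. When $A$ is not real, the energy method loses a derivative. We define the ray transform of $b$ on segments, and its size, by
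\[
\I b(x,h)=\int_0^1b(x+rh)\cdot h\,dr,\qquad [b]=\sup_{x,h\in\R^n}|\I b(x,h)|.
\]
Physically, a fast wave which crosses a segment is damped or amplified by the factor $\exp(-\frac12\re\I b)$. This suggests the condition
\begin{equation}\label{T}
[\re b]<\infty .
\end{equation}

Takeuchi \cite{T74,T80} claimed that \eqref{T} is sufficient for well-posedness in $L^2$. Mizohata \cite{M81,M85} found an error in the argument. He showed that \eqref{T} is necessary, and that it is sufficient if in addition
\begin{equation}\label{Miz}
\sup_{x\in\R^n,\,|\theta|=1}\int_0^\infty|\p^\alpha b(x+r\theta)|\,dr<\infty\qquad\text{for all }|\alpha|\geq1 .
\end{equation}
For $n=1$ a gauge transformation shows that \eqref{T} suffices. For $n\geq2$ the two conditions are far apart, and the problem is to find what has to be added to \eqref{T}. Condition \eqref{Miz} involves infinitely many derivatives and ignores cancellation. It is also destroyed by the gauge transformation $b\mapsto b+2\,d\phi$, $\phi\in\B$, which preserves both \eqref{T} and well-posedness.

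Marzuola, Metcalfe and Tataru \cite{MMT} extended Mizohata's theorem to rough pseudodifferential evolutions, again assuming absolute integrability of derivatives along the flow. Doi \cite{Doi} and Kenig, Ponce and Vega \cite{KPV} used local smoothing to treat coefficients whose real part decays at infinity. Their hypotheses are not comparable with ours. For well-posedness with loss of derivatives we refer to Ichinose \cite{Ich} and Tarama \cite{Tar}.

The same problem gave rise to the Mizohata--Takeuchi conjecture, which bounds weighted $L^2$ norms of free waves by the ray transform of a nonnegative weight. Carbery, Iliopoulou and Wang \cite{CIW} proved it with a power loss. Cairo \cite{Cai} disproved the conjecture, and a power loss is now known to be unavoidable, even for the parabola \cite{CZ,CFKOZZ}. A proof of well-posedness therefore cannot rest on a lossless estimate of this type.

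Our starting point is Bellassoued's work \cite{Bel} on the inverse problem for the magnetic Schr\"odinger equation. He uses geometrical optics solutions in the fast time $2\lambda t$, whose amplitude is the exponential of the ray transform of the potential. He compares two potentials, isolates the term that is linear in their difference, and absorbs the rest. In this way the solutions control the ray transform. We run the comparison in the other direction, so that the ray transform controls the solutions, and we apply it to two consecutive frequency truncations of $b$.

\subsection{Notations and well-posedness}
We write $\norm{\cdot}$ for the norm of $L^2(\R^n)$ and for the associated operator norm. The spectrum of a function is the support of its Fourier transform. We set
\[
S(t)=e^{it\Delta},\qquad L_b=i(\Delta+b\cdot\nabla),
\]
and call $S(t)f$ a free wave.

Problem \eqref{1.1} is \emph{well posed in $L^2$} if, for some $T>0$ and all $u_0\in L^2$ and $F\in C([-T,T];L^2)$, it has a unique solution $u\in C([-T,T];L^2)$, and
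\begin{equation}\label{1.4}
\norm{u(t)}\leq C\Big(\norm{u_0}+\Big|\int_0^t\norm{F(r)}dr\Big|\Big).
\end{equation}
By iteration, the same then holds for every $T$.

\begin{theorem}[Mizohata \cite{M81,M85}]\label{Th0}
If \eqref{1.1} is well posed in $L^2$, then \eqref{T} holds.
\end{theorem}

\subsection{A sharp criterion}
Our main result is the following converse.

\begin{theorem}\label{Th1}
Let $n\geq2$. There is $s=s(n)\in(1,2)$ with the following property. Let $b,c\in\B$ and assume that
\begin{equation}\label{H}
\sup_{h\in\R^n}\norm{\nabla_x\I b(\cdot,h)}_{C^{0,s-1}(\R^n)}<\infty .
\end{equation}
Then \eqref{1.1} is well posed in $L^2$ if and only if \eqref{T} holds.
\end{theorem}

Since $\p_x^\alpha\I b=\I\p^\alpha b$, we obtain at once

\begin{corollary}\label{C1}
If $[\p^\alpha b]<\infty$ for $|\alpha|=1,2$, then \eqref{1.1} is well posed in $L^2$ if and only if \eqref{T} holds.
\end{corollary}

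This hypothesis is gauge invariant and much weaker than \eqref{Miz}. For example, $b=\psi(x_2)\sin x_1\,dx^2$ satisfies it when $0\neq\psi\in C_0^\infty(\R)$. No gauge transform of this form satisfies \eqref{Miz}, because $db$ is not integrable along lines. If $b$ has compact spectrum, each $\p^\alpha b$ is the convolution of $b$ with an integrable kernel, so we also have

\begin{corollary}
If $b$ is real and has compact spectrum, then \eqref{T} is necessary and sufficient for well-posedness in $L^2$.
\end{corollary}

The number of derivatives in Corollary \ref{C1} is optimal in every dimension $n\geq2$.

\begin{theorem}\label{Th2}
Let $n\geq2$. There is $b\in\B$ such that $[\p^\alpha b]<\infty$ for $|\alpha|\leq1$, and \eqref{1.1} is not well posed in $L^2$ for any $c\in\B$.
\end{theorem}

Thus the least admissible integer order is two. We do not determine the infimum of the admissible H\"older exponents in \eqref{H}; the two theorems place it in $[1,2)$. Nor do we characterize well-posedness when \eqref{H} fails.

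The exponential amplitude used below already appears in \cite{M81}. Its correction in Section 3 is the classical Rytov approximation. The only deep tool is the fractal $L^2$ estimate of Du and Zhang \cite{DZ}. The example in Theorem \ref{Th2} is a superposition of Fresnel zone plates. As in \cite{Cai}, it uses lacunary scales, of which any given line detects only a bounded number.

The paper is organized as follows. Section 2 deals with the ray transform and its relation to products of free waves. Section 3 contains the construction of geometrical optics solutions. Theorems \ref{Th1} and \ref{Th2} are proved in Sections 4 and 5. Appendix A treats the Cauchy problem when all derivatives of the ray transform are bounded.

\section{The ray transform on segments}

\subsection{Ray transform of $1$-forms}
Fix a real even $\varphi\in C_0^\infty(\R^n)$, supported in $\{|k|\leq1\}$ and equal to $1$ for $|k|\leq1/2$. For $\mu=2,4,8,\dots$ we set
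\[
b_\mu=\varphi(D/\mu)b,\qquad\beta_\mu=b_\mu-b_{\mu/2}.
\]
The spectrum of $\beta_\mu$ lies in $\{\mu/4\leq|k|\leq\mu\}$.

\begin{lemma}\label{L2.1}
Assume \eqref{T} and \eqref{H} with $1<s<2$. Then, with constants independent of $\mu$,
\begin{gather*}
[\re b_\mu]+\sum_j[\p_jb_\mu]\leq C,\qquad[\p^\alpha b_\mu]\leq C_\alpha\mu^{|\alpha|-s}\quad(|\alpha|\geq2),\\
[\p^\alpha\beta_\mu]\leq C_\alpha\mu^{|\alpha|-s}\quad(|\alpha|\geq0),\qquad
\norm{b_\mu}_{C^m}+\mu^3\norm{\beta_\mu}_{C^m}\leq C_m .
\end{gather*}
\end{lemma}

\begin{proof}
The operator $\I$ commutes with convolution in $x$, and the kernel of $\varphi(D/\mu)$ is real and bounded in $L^1$. This gives the first bound. If $K$ is a Schwartz function with $\int K=0$, then \eqref{H} gives
\[
|\mu^nK(\mu\,\cdot)*\p_j\I b(\cdot,h)|\leq C\mu^{1-s}.
\]
The functions $\p^\alpha\I b_\mu$ for $|\alpha|\geq2$, and $\p^\alpha\I\beta_\mu$ for every $\alpha$, are finite sums of such terms multiplied by $\mu^{|\alpha|-1}$. The last bound follows from $b\in\B$.
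\end{proof}

To a $1$-form $a\in\B$ we associate the function
\[
\Phi_a(t,x,\xi)=\tfrac12\I a(x,-2t\xi)=-\int_0^ta(x-2r\xi)\cdot\xi\,dr .
\]
It solves the transport equation
\begin{equation}\label{2.1}
(\p_t+2\xi\cdot\nabla_x)\Phi_a=-a\cdot\xi,\qquad\Phi_a|_{t=0}=0 .
\end{equation}

\begin{lemma}\label{L2.2}
We have $|\re\Phi_a|\leq[\re a]$ and, for all multi-indices $\alpha,\gamma$,
\[
|\p_x^\alpha\p_\xi^\gamma\Phi_a|\leq C_{\alpha\gamma}|t|^{|\gamma|}\big([\p^{\alpha+\gamma}a]+\norm{a}_{C^{|\alpha|+|\gamma|}}\big).
\]
\end{lemma}

\begin{proof}
The first bound is clear. Differentiating under the integral, we find
\[
\p_x^\alpha\p_\xi^\gamma\Phi_a=\int_0^t(-2r)^{|\gamma|}\p_r\Phi_{\p^{\alpha+\gamma}a}\,dr-\sum_j\gamma_j\int_0^t(-2r)^{|\gamma|-1}\p^{\alpha+\gamma-e_j}a_j(x-2r\xi)\,dr .
\]
We integrate by parts in the first integral and estimate the others directly.
\end{proof}

\subsection{Ray transform and products of free waves}
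We recall the estimate of Du and Zhang \cite[Corollary 1.7]{DZ}, in the case of $n$-dimensional sets.

\begin{theorem}\label{DZ}
Let $R,\Gamma\geq1$, and let $X$ be a union of lattice unit cubes in the ball $B(0,R)\subset\R^{1+n}$. Assume that each ball of radius $r\geq1$ contains at most $\Gamma r^n$ of these cubes. If $f$ has spectrum in the unit ball, then for every $\varepsilon>0$
\[
\norm{S(t)f}_{L^2(X)}\leq C_\varepsilon\Gamma^{\frac1{n+1}}R^{\frac n{2(n+1)}+\varepsilon}\norm{f}.
\]
\end{theorem}

By a parabolic dilation, the unit ball of frequencies may be replaced by any fixed ball $\{|\xi|\leq\rho\}$.

The estimate also holds, for sets $X\subset\R^{1+n}$ with the same counting property, on the whole slab $X\cap([0,R]\times\R^n)$. To see this, write $S(t)f=S(t)\varphi(D/2\rho)f$. For $0\leq t\leq R$ and $|y|\geq8\rho R$, integration by parts shows that the kernel of $S(t)\varphi(D/2\rho)$ is $O(|y|^{-n-1})$. Tile $\R^n$ by cubes $Q$ of side $R$, and let $Q^*$ be the $8\rho R$-neighborhood of $Q$. On $[0,R]\times Q$ we apply Theorem \ref{DZ} to $\varphi(D/2\rho)(1_{Q^*}f)$. The squares of these bounds can be summed, since the $Q^*$ have bounded overlap. The remaining parts are dominated by $C(|y|^{-n-1}1_{|y|\geq R})*|f|$, whose norm in $L^2([0,R]\times\R^n)$ is at most $CR^{-1/2}\norm f$.

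From now on we put
\[
\kappa=\frac1{n+6},\qquad\rho=2\sqrt n+1,\qquad H=16(2\rho^2+1).
\]
The next lemma is an estimate of Mizohata--Takeuchi type for weights without sign. What matters is that the exponent of $R$ is less than one.

\begin{lemma}\label{L2.4}
Let $R\geq1$, and let $w\in L^\infty(\R^{1+n})$ vanish outside a time interval of length $R$. Assume that each $w(t,\cdot)$ has spectrum in $\{1/4\leq|k|\leq1\}$, and that
\begin{equation}\label{2.2}
\Big|\int_Jw(t,y+t\eta)\,dt\Big|\leq1
\end{equation}
for all intervals $J$, all $y\in\R^n$ and all $|\eta|\leq H$. If $v_j=S(t)f_j$, $j=1,2$, have spectrum in $\{|\xi|\leq\rho\}$, then
\[
\Big|\iint w\,v_1\overline{v}_2\,dy\,dt\Big|\leq C_nR^{1-\kappa}\norm{f_1}\norm{f_2}.
\]
\end{lemma}

\begin{proof}
We may assume that the time interval is $[0,R]$ and that $\norm{f_j}=1$.

\emph{Step 1: smoothing in time.} Let $\psi$ be a real even Schwartz function on $\R$ such that $\widehat\psi=1$ on $[-\rho^2,\rho^2]$ and $\widehat\psi=0$ outside $[-2\rho^2,2\rho^2]$. The time frequencies of $v_1\overline v_2$ lie in $[-\rho^2,\rho^2]$. The integral is therefore unchanged if $w$ is replaced by its convolution in time $\widetilde w=\psi*w$.

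Condition \eqref{2.2} is invariant under translations, so $\widetilde w$ satisfies it with the constant $\norm\psi_{L^1}$. Moreover $\widetilde w=\psi'*G$, where $G(t,y)=\int_0^tw(r,y)\,dr$ is bounded by $1$ and is independent of $t$ for $t<0$ and for $t>R$. Hence
\begin{equation}\label{2.3}
|\widetilde w(t,y)|\leq C\big(1+\operatorname{dist}(t,[0,R])\big)^{-2}.
\end{equation}
In particular, the times outside $[0,R]$ contribute $O(1)$ to the integral.

\emph{Step 2: the weight is sparse.} We claim that every ball $B\subset\R^{1+n}$ of radius $r\geq1$ satisfies
\begin{equation}\label{2.4}
\sum_{Q\subset B}\sup_Q|\widetilde w|^2\leq Cr^n,
\end{equation}
where $Q$ runs over the lattice unit cubes.

Let $z_0=(t_0,y_0)$ be the center of $B$. Fix a Schwartz function $\chi$ on $\R^{1+n}$, with spectrum in the ball of radius $1/8$, such that $|\chi|\geq1$ on the unit ball. Set $g(z)=\chi((z-z_0)/r)\widetilde w(z)$. The spectrum of $g$ lies in
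\[
\{(\sigma,k):\ |\sigma|\leq2\rho^2+1,\ 1/8\leq|k|\leq2\}.
\]
Let $g_\eta(y)=\int g(t,y+t\eta)\,dt$. For $|\eta|\leq H$, the primitive of $\widetilde w$ along the line is bounded. An integration by parts then gives
\[
|g_\eta(y)|\leq C\big(1+|y+t_0\eta-y_0|/r\big)^{-n-1},\qquad\text{so that}\quad\norm{g_\eta}^2\leq Cr^n .
\]
On the other hand, $\widehat{g_\eta}(k)=\widehat g(-k\cdot\eta,k)$. For $1/8\leq|k|\leq2$, the image of Lebesgue measure on $\{|\eta|\leq H\}$ under $\eta\mapsto-k\cdot\eta$ has a density bounded from below on $\{|\sigma|\leq H/16\}$. By the choice of $H$ and Plancherel's theorem,
\[
\norm g_{L^2(\R^{1+n})}^2\leq C\int_{|\eta|\leq H}\norm{g_\eta}^2d\eta\leq Cr^n .
\]
Since $g$ has bounded spectrum, Sobolev's inequality on each cube gives $\sum_Q\sup_Q|g|^2\leq C\norm g^2_{L^2(\R^{1+n})}$. This proves \eqref{2.4}.

\emph{Step 3: conclusion.} Let $X$ be the union of the lattice unit cubes on which $\sup|\widetilde w|>R^{-\kappa}$. By \eqref{2.4}, it has the counting property of Theorem \ref{DZ} with $\Gamma=CR^{2\kappa}$. Outside $X$ we use conservation of the $L^2$ norm. On $X$ we use \eqref{2.3} and the slab form of Theorem \ref{DZ}. We obtain
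\[
\int_0^R\!\!\int|\widetilde w\,v_1v_2|\,dy\,dt\leq R^{1-\kappa}+C_\varepsilon R^{\frac{n+4\kappa}{n+1}+2\varepsilon}.
\]
Since $\kappa(n+5)<1$, we have $\frac{n+4\kappa}{n+1}<1-\kappa$. It remains to take $\varepsilon$ small.
\end{proof}

We now estimate the first Born term of a $1$-form.

\begin{proposition}\label{P2.5}
Let $\mu,R\geq1$, and let $\beta\in\B$ have spectrum in $\{\mu/4\leq|k|\leq\mu\}$. The operator
\begin{equation}\label{2.5}
B(t)=\int_0^tS(t-r)\,i\beta\cdot\nabla S(r)\,dr
\end{equation}
satisfies
\[
\norm{B(t)}\leq C_nR^{1-\kappa}\big([\beta]+R\mu^{-1}\norm\beta_{L^\infty}\big),\qquad|t|\leq R\mu^{-2}.
\]
\end{proposition}

\begin{proof}
The dilation $\beta\mapsto\mu^{-1}\beta(\cdot/\mu)$, $t\mapsto\mu^2t$ preserves $[\beta]$, so we may assume $\mu=1$. Let $I$ be the interval between $0$ and $t$. We must estimate
\[
\int_I\big(\beta\cdot\nabla S(r)f,\,S(r)g\big)\,dr
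\]
for $f,g$ with compact spectrum. Decompose $f=\sum f_m$ and $g=\sum g_m$, where $f_m,g_m$ have spectrum in the cubes $m+[0,1)^n$, $m\in\Z^n$. Only the pairs with $|m-m'|\leq\sqrt n+1$ contribute. By the Cauchy--Schwarz inequality it is enough to treat one such pair.

By Galilean invariance,
\[
S(r)f_m=e^{i(x\cdot m-r|m|^2)}v_1(r,x-2rm),\qquad S(r)g_{m'}=e^{i(x\cdot m-r|m|^2)}v_2(r,x-2rm),
\]
where $v_1,v_2$ are free waves with spectrum in $\{|\xi|\leq\rho\}$. The term in which $\nabla$ falls on $v_1$ is at most $\rho R\norm\beta_{L^\infty}\norm{f_m}\norm{g_{m'}}$. The other term equals $i\iint w\,v_1\overline v_2$, where
\[
w(r,y)=1_I(r)\,\beta(y+2rm)\cdot m .
\]
Writing $m=\frac12(2m+\eta)-\frac12\eta$, we find for $|\eta|\leq H$
\[
\Big|\int_Jw(r,y+r\eta)\,dr\Big|\leq\tfrac12[\beta]+\tfrac12HR\norm\beta_{L^\infty},
\]
uniformly in $m$. Lemma \ref{L2.4} completes the proof.
\end{proof}

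\section{Geometrical optics solutions}

For a symbol $p(t,x,\xi)$ and a Schwartz function $f$, let
\[
\W[p](t)f(x)=(2\pi)^{-n}\int e^{i(x\cdot\xi-t|\xi|^2)}p(t,x,\xi)\widehat f(\xi)\,d\xi=\Op(p(t))S(t)f .
\]
Differentiation under the integral gives
\begin{equation}\label{3.1}
(\p_t-L_a)\W[p]=\W\big[(\p_t+2\xi\cdot\nabla-i\Delta+a\cdot\xi-ia\cdot\nabla)p\big],
\end{equation}
where $\nabla$ and $\Delta$ act in $x$. In particular, by \eqref{2.1},
\begin{equation}\label{3.2}
(\p_t-L_a)\W[e^{\Phi_a}]=\W[q_ae^{\Phi_a}],\qquad q_a=-i\big(\Delta\Phi_a+\nabla\Phi_a\cdot\nabla\Phi_a+a\cdot\nabla\Phi_a\big).
\end{equation}

We measure symbols with the norm
\[
|p|_\mu=\max_{|\alpha|,|\gamma|\leq N}\mu^{|\gamma|-|\alpha|}\sup_{x,\xi}|\p_x^\alpha\p_\xi^\gamma p| .
\]
It satisfies $|pp'|_\mu\leq C|p|_\mu|p'|_\mu$. We fix $N=N(n)$ so large that
\begin{align}
\norm{\Op(p)}&\leq C|p|_\mu,\label{3.3}\\
\norm{\Op(p)\Op(p')-\Op(pp')}&\leq C|\nabla_\xi p|_\mu|\nabla_xp'|_\mu .\label{3.4}
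\end{align}
For $\mu=1$ these are the Calder\'on--Vaillancourt theorem and the composition formula with first order remainder in the class $S^0_{0,0}$; see \cite[Chapters 2 and 7]{Kum}. The general case follows by dilation.

We can now fix the exponent in Theorem \ref{Th1} and the time scale:
\begin{equation}\label{3.5}
\delta=\frac1{8(N+n+2)},\qquad s=2-\frac{\kappa\delta}2,\qquad R=\mu^\delta,\qquad\tau_\mu=R\mu^{-2}.
\end{equation}
Thus $R^{N+n+2}=\mu^{1/8}$ and $R^\kappa=\mu^{2(2-s)}$. Until the end of Section 4 we assume \eqref{T} and \eqref{H}. Constants may depend on $b$, but not on $\mu$.

\begin{lemma}\label{L3.1}
For each $\mu$ there are operators $W_j(t),E_j(t)$, $j=0,1$, such that $W_j(0)=\mathrm{Id}$ and
\[
(\p_t-L_{b_{\mu/2}})W_0=E_0,\qquad(\p_t-L_{b_\mu})W_1=E_1 .
\]
For $|t|\leq\tau_\mu$ they satisfy
\begin{gather}
\norm{W_j(t)}\leq C,\qquad\norm{E_j(t)}\leq C\mu^{1/8},\qquad\norm{E_1(t)-E_0(t)}\leq C\mu^{-7/8},\label{3.6}\\
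\norm{W_1(t)-W_0(t)}\leq C\tau_\mu\,\mu^{s-2}.\label{3.7}
\end{gather}
\end{lemma}

\begin{proof}
Write $a=b_{\mu/2}$, $\beta=\beta_\mu$ and $\Phi=\Phi_a$, and let $|t|\leq\tau_\mu$. By Lemmas \ref{L2.1} and \ref{L2.2},
\[
|\re\Phi|+|\nabla_x\Phi|\leq C,\qquad|\nabla_\xi\Phi|\leq CR\mu^{-2}.
\]
Since $\mu^{2-s}\leq R$, the same lemmas give
\begin{equation}\label{3.8}
|\p_x^\alpha\p_\xi^\gamma\Theta|\leq C\tau_\mu^{|\gamma|}\mu^{|\alpha|+|\gamma|-s}\leq CR^{|\gamma|+1}\mu^{|\alpha|-|\gamma|-2}.
\end{equation}
This holds for $\Theta=\Phi$ when $|\alpha|+|\gamma|\geq2$, and for $\Theta=\Phi_\beta$ with all $\alpha,\gamma$. Consequently
\begin{equation}\label{3.9}
|e^\Phi|_\mu+|\nabla_x\Phi|_\mu\leq C,\qquad|\Delta\Phi|_\mu\leq C\mu^{1/8},\qquad|\nabla_\xi\Phi|_\mu\leq C\mu^{-15/8}.
\end{equation}

For the increment $\beta$ we keep diffraction in the transport equation. Let $K_r$ be the kernel with Fourier transform $e^{-ir|k|^2}\varphi(k/2\mu)$, and set
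\[
\Psi(t)=\int_0^tK_r*\p_r\Phi_\beta(r)\,dr=K_t*\Phi_\beta(t)-\int_0^t\p_rK_r*\Phi_\beta(r)\,dr,
\]
where the convolutions are in $x$. The integrand of the first expression is $-(K_r*\beta)(x-2r\xi)\cdot\xi$. It is annihilated by $\p_r+2\xi\cdot\nabla-i\Delta$, and it equals $-\beta\cdot\xi$ at $r=0$. Hence
\begin{equation}\label{3.10}
(\p_t+2\xi\cdot\nabla-i\Delta)\Psi=-\beta\cdot\xi,\qquad\Psi|_{t=0}=0 .
\end{equation}
After a dilation by $\mu$, the inequality $\norm K_{L^1}\leq C\|\widehat K\|_{H^n}$ gives
\[
\norm{K_r}_{L^1}+\mu^{-2}\norm{\p_rK_r}_{L^1}\leq CR^n,\qquad|r|\leq\tau_\mu .
\]
The second expression for $\Psi$ and \eqref{3.8} now yield
\begin{equation}\label{3.11}
|\Psi|_\mu\leq C\mu^{-15/8},\qquad|\nabla_x\Psi|_\mu\leq C\mu^{-7/8}.
\end{equation}

We define $W_0=\W[e^\Phi]$ and $W_1=\W[e^{\Phi+\Psi}]$. By \eqref{3.1}, \eqref{3.2} and \eqref{3.10}, we have $E_0=\W[q_ae^\Phi]$ and $E_1=\W[(q_a+q')e^{\Phi+\Psi}]$, where
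\[
q'=-i\big(2\nabla\Phi\cdot\nabla\Psi+\nabla\Psi\cdot\nabla\Psi+(a+\beta)\cdot\nabla\Psi+\beta\cdot\nabla\Phi\big).
\]
From \eqref{3.9}, \eqref{3.11} and Lemma \ref{L2.1} we get
\[
|q_a|_\mu\leq C\mu^{1/8},\qquad|q'|_\mu\leq C\mu^{-7/8},\qquad|e^\Psi-1|_\mu\leq C\mu^{-15/8}.
\]
Together with \eqref{3.3}, these bounds prove \eqref{3.6}.

It remains to prove \eqref{3.7}. We have $|e^\Psi-1-\Psi|_\mu\leq C\mu^{-15/4}$ and $|\nabla_\xi e^\Phi|_\mu|\nabla_x\Psi|_\mu\leq C\mu^{-11/4}$. Thus \eqref{3.3} and \eqref{3.4} give
\[
\norm{W_1-W_0-\Op(e^\Phi)\W[\Psi]}\leq C\mu^{-11/4}\leq C\tau_\mu\,\mu^{s-2}.
\]
By \eqref{3.1} and \eqref{3.10}, $(\p_t-i\Delta)\W[\Psi]=i\beta\cdot\nabla S(t)$ and $\W[\Psi](0)=0$. Therefore $\W[\Psi]$ is exactly the Born term \eqref{2.5}. Proposition \ref{P2.5} and Lemma \ref{L2.1} give
\[
\norm{\W[\Psi](t)}\leq CR^{1-\kappa}\mu^{-s}=C\tau_\mu R^{-\kappa}\mu^{2-s}=C\tau_\mu\,\mu^{s-2}.
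\]
Since $\Op(e^\Phi)$ is uniformly bounded, \eqref{3.7} follows.
\end{proof}

\section{Well-posedness of the Cauchy problem}

By Lemmas \ref{L2.1} and \ref{LA.2}, each $L_{b_\mu}$ generates a group $U_\mu(t)$ on every space $H^m$. The purpose of this section is to bound these groups independently of $\mu$.

\subsection{Preliminary estimates}

\begin{lemma}\label{L4.1}
There are constants $C_0,C_1$ such that, for all large $\mu$ and all $|t|\leq\tau_\mu$,
\[
\norm{U_\mu(t)}\leq C_0,\qquad\norm{U_\mu(t)-U_{\mu/2}(t)}\leq C_1\tau_\mu\,\mu^{s-2}.
\]
\end{lemma}

\begin{proof}
Put $V_0=U_{\mu/2}$ and $V_1=U_\mu$. For a Schwartz function $f$, the function $W_j(t)f$ is smooth in $t$ with values in the Schwartz space. Duhamel's formula gives
\begin{equation}\label{4.1}
V_j(t)=W_j(t)-\int_0^tV_j(t-r)E_j(r)\,dr .
\end{equation}
All suprema below are taken over $|t|\leq\tau_\mu$, and they are finite. By \eqref{3.6},
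\[
\sup\norm{V_j}\leq C+C\tau_\mu\mu^{1/8}\sup\norm{V_j}.
\]
Since $\tau_\mu\mu^{1/8}\to0$, the last term can be absorbed, which proves the first bound. Subtracting the two identities \eqref{4.1} and using \eqref{3.6} and \eqref{3.7}, we find
\[
\sup\norm{V_1-V_0}\leq C\tau_\mu\,\mu^{s-2}+C\tau_\mu\mu^{1/8}\sup\norm{V_1-V_0}+C\tau_\mu\,\mu^{-7/8}.
\]
We absorb the middle term and note that $\mu^{-7/8}\leq\mu^{s-2}$.
\end{proof}

\begin{lemma}\label{L4.2}
There are $\mu_0$ and $C$ such that $\norm{U_\mu(t)}\leq Ce^{C|t|}$ for all $\mu\geq\mu_0$ and $t\in\R$.
\end{lemma}

\begin{proof}
Let $\mu_0$ be a large dyadic number, let $T_0=\tau_{\mu_0}\leq1$, and set
\[
m_\mu=\sup_{|t|\leq T_0}\norm{U_\mu(t)}\in[1,\infty).
\]
By Lemma \ref{L4.1}, $m_{\mu_0}\leq C_0$. Let $\mu>\mu_0$ and $|t|\leq T_0$. Put $l=\lceil1/\tau_\mu\rceil$ and $r=t/l$, so that $|r|\leq\tau_\mu$ and $l\tau_\mu\leq2$. The group property gives
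\[
U_\mu(t)-U_{\mu/2}(t)=\sum_{j=0}^{l-1}U_\mu(jr)\big(U_\mu(r)-U_{\mu/2}(r)\big)U_{\mu/2}((l-1-j)r).
\]
By Lemma \ref{L4.1}, $m_\mu\leq m_{\mu/2}+2C_1\mu^{s-2}m_\mu m_{\mu/2}$, that is,
\[
\frac1{m_\mu}\geq\frac1{m_{\mu/2}}-2C_1\mu^{s-2}.
\]
The constants $C_0,C_1$ do not depend on $\mu_0$, and $s<2$. We may therefore fix $\mu_0$ so large that the sum of $2C_1\mu^{s-2}$ over the dyadic $\mu>\mu_0$ is at most $1/(2C_0)$. Then $m_\mu\leq2C_0$ for all $\mu\geq\mu_0$. The group property extends the bound to all times.
\end{proof}

\subsection{End of the proof of Theorem \ref{Th1}}
Necessity is Theorem \ref{Th0}. We prove sufficiency.

Let $u_0\in\bigcap_mH^m$ and $u_\mu=U_\mu(t)u_0$. Then
\[
(\p_t-L_{b_\mu})\p^\alpha u_\mu=[\p^\alpha,ib_\mu\cdot\nabla]u_\mu .
\]
The commutator has order at most $|\alpha|$, and its coefficients are bounded uniformly in $\mu$. Lemma \ref{L4.2} and Gronwall's lemma show that the $U_\mu(t)$ are bounded on each $H^m$, uniformly for $\mu\geq\mu_0$ and $|t|\leq T$. Moreover
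\[
u_\mu(t)-u_{\mu'}(t)=\int_0^tU_\mu(t-r)\,i(b_\mu-b_{\mu'})\cdot\nabla u_{\mu'}(r)\,dr,
\]
and $b_\mu\to b$ in every $C^m$. Hence $u_\mu$ converges in $C([-T,T];H^m)$ for every $m$.

By density, the limit defines a strongly continuous family $U(t)$ of bounded operators on each $H^m$, $m\geq0$, with $(\p_t-L_b)U=0$ and $U(0)=\mathrm{Id}$. The integral equation
\[
u(t)=U(t)u_0+i\int_0^tU(t-r)\big(c\,u(r)-F(r)\big)\,dr
\]
is solved by iteration in $C([-T,T];H^m)$, for data in $H^m$. Its solution satisfies \eqref{1.1} and \eqref{1.4}.

The first order coefficient of the formal adjoint $P^*$ is $-\overline b$, which also satisfies \eqref{T} and \eqref{H}. The same construction therefore solves $P^*v=0$ in $H^2$. Uniqueness follows from Lemma \ref{LA.1}. \qed

\section{Ill-posedness under a condition of first order}

We first construct the example for an equation in one transversal variable $y\in\R$. For a function $w(t,y)$ we set
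\[
\norm w_*=\sup\Big|\int_Jw(t,y+t\eta)\,dt\Big|,
\]
the supremum being taken over all intervals $J$ and all $y,\eta\in\R$. For a periodic function of $y$, we denote by $\norm\cdot_\sharp$ the square root of the mean value of its squared modulus.

\subsection{Preliminary estimates}
For $\chi\in C_0^\infty((1,2)^2)$ and $\mu\geq1$, we introduce the $\mu$-periodic function
\[
w_\mu[\chi](t,y)=\sum_{l\in\Z}\chi(t,y/\mu-l)\,e^{i(y-\mu l)^2/4t}.
\]

\begin{lemma}\label{L5.1}
For all $J$, $y$ and $\eta$,
\[
\Big|\int_Jw_\mu[\chi](t,y+t\eta)\,dt\Big|\leq C\norm\chi_{C^1}\big(\mu^{-2}+\mu^{-1}1_{\{\mu/8\leq|\eta|\leq4\mu\}}\big).
\]
\end{lemma}

\begin{proof}
Put $p=y-\mu l$. The term of index $l$ is integrated over the interval
\[
J_l=\{t\in J\cap[1,2]:\ \mu\leq p+t\eta\leq2\mu\},
\]
which is nonempty for at most $2+|\eta|/\mu$ values of $l$. The amplitude has supremum and total variation $O(\norm\chi_{C^1})$ on $J_l$. The function $z=(p+t\eta)/t$ is monotone on $J_l$, with values in $[\mu/2,2\mu]$. The phase $\vartheta=(p+t\eta)^2/4t$ satisfies
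\[
\vartheta'=\frac{z(2\eta-z)}4,\qquad\vartheta''=\frac{(\eta-z)^2}{2t}\geq0 .
\]

If $|\eta|<\mu/8$ or $|\eta|>4\mu$, then $\vartheta'$ is monotone and $|\vartheta'|\geq C^{-1}\mu(\mu+|\eta|)$. By van der Corput's lemma \cite[Chapter VIII]{St}, each term is $O(\mu^{-1}(\mu+|\eta|)^{-1})$. Their sum is $O(\mu^{-2})$.

For the other values of $\eta$ there are at most six terms. Each $J_l$ splits into at most three intervals, on each of which one of the following holds. Either $|2\eta-z|\geq\mu/4$, and then $|\vartheta'|\geq\mu^2/32$. Or $|2\eta-z|\leq\mu/4$, and then $|\eta-z|\geq\mu/8$ and $\vartheta''\geq\mu^2/256$. In both cases van der Corput's lemma gives $O(\mu^{-1})$.
\end{proof}

\begin{lemma}\label{L5.2}
For every $\varepsilon>0$ there are smooth functions $V(t,y)$ and $v(t,y)$, periodic in $y$ with the same period, such that $V=0$ for $t\notin[1,2]$ and
\begin{gather*}
\norm V_*+\norm{\p_yV}_*\leq\varepsilon,\\
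\p_tv=i\p_y^2v+Vv,\qquad v(0,\cdot)=1,\qquad\norm{v(3)}_\sharp\geq\varepsilon^{-1}.
\end{gather*}
\end{lemma}

\begin{proof}
Fix $\chi(t,\zeta)\geq0$, not identically zero, and let $w=\sum_{j=1}^Mw_{4^j}[\chi]$. This function has period $4^M$. We have
\[
\p_yw_\mu[\chi]=\mu\,w_\mu\Big[\frac{i\zeta}{2t}\chi+\mu^{-2}\p_\zeta\chi\Big].
\]
A given $\eta$ satisfies $\mu/8\leq|\eta|\leq4\mu$ for at most three values $\mu=4^j$. Hence Lemma \ref{L5.1} gives
\begin{equation}\label{5.1}
\norm w_*+\norm{\p_yw}_*\leq C,
\end{equation}
with $C$ independent of $M$.

Next consider $Z_\mu=\int e^{-it\p_y^2}w_\mu[\chi](t)\,dt$. Its Fourier coefficient at $k\in(2\pi/\mu)\Z$ is
\[
\frac1\mu\iint\chi(t,y/\mu)e^{i(y-2tk)^2/4t}\,dy\,dt=\frac1\mu\int(4\pi it)^{1/2}\big(e^{it\mu^{-2}\p_\zeta^2}\chi\big)(t,2tk/\mu)\,dt .
\]
Since $e^{it\mu^{-2}\p_\zeta^2}\chi-\chi=O(\mu^{-2})$ in the Schwartz space, this coefficient equals
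\[
\mu^{-1}G(k/\mu)+O\big(\mu^{-3}(1+|k|/\mu)^{-1}\big),\qquad G(\zeta)=\int(4\pi it)^{1/2}\chi(t,2t\zeta)\,dt .
\]
The function $G$ is smooth, nonzero and supported in $(1/4,1)$. Let $Z_\mu^0$ have the Fourier coefficients $\mu^{-1}G(k/\mu)$. By Parseval's identity,
\[
\|Z_\mu-Z_\mu^0\|_\sharp\leq C\mu^{-2},\qquad\lim_{\mu\to\infty}\|Z_\mu^0\|_\sharp^2=\frac1{2\pi}\int|G|^2>0 .
\]
The functions $Z^0_{4^j}$ have disjoint spectra. Therefore $Z=\sum_{j=1}^MZ_{4^j}$ satisfies $\norm Z_\sharp\geq c_0M^{1/2}$ for large $M$, with $c_0>0$.

For $z\in\mathbb C$, let $v_z$ be the smooth periodic solution of $\p_tv=i\p_y^2v+zwv$ with $v(0)=1$. The Duhamel series shows that $v_z(3)$ is an entire function of $z$, whose derivative at $0$ is $e^{3i\p_y^2}Z$. By Cauchy's inequality, there is $z$ with $|z|=M^{-1/4}$ and $\norm{v_z(3)}_\sharp\geq c_0M^{1/4}$. In view of \eqref{5.1}, the functions $V=zw$ and $v=v_z$ have the required properties when $M$ is large.
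\end{proof}

\subsection{End of the proof of Theorem \ref{Th2}}
Write $x=(x_1,x')$. Fix $\phi\in C_0^\infty(\R^n)$ supported in the unit ball, with $\norm\phi=1$. Fix $\psi\in C_0^\infty(\R^{n-1})$ equal to $1$ on the unit ball. Given $\varepsilon>0$, take $V,v$ from Lemma \ref{L5.2}. For large $\lambda$, put $\ell=\lambda^{1/2}$ and
\begin{align*}
a&=-\lambda^{-1}V(x_1/2\lambda,x_2)\,\psi(x'/\ell)\,dx^1,\\
u&=\ell^{-n/2}e^{i(\lambda x_1-\lambda^2t)}\phi\Big(\frac{x_1-2\lambda t}\ell,\frac{x'}\ell\Big)v(t,x_2).
\end{align*}
The form $a$ has compact support, and $a\to0$ in every $C^m$ as $\lambda\to\infty$.

We first estimate its ray transform. The integrals of $a$ and of its derivatives vanish on segments orthogonal to the $x_1$-axis. Any other segment can be parametrized by $t=x_1/2\lambda$, and the integral of $a$ becomes
\[
-2\int_JV(t,y+t\eta)\,\psi(x'(t)/\ell)\,dt
\]
with $x'(t)$ affine. The cutoff $\psi$ and its derivatives have uniformly bounded variation along lines. Integrating by parts, we get $[a]+\sum_{j\geq2}[\p_ja]\leq C\varepsilon$, where $C$ depends only on $\psi$. Also $[\p_1a]\leq C\lambda^{-1}\sup|\p_tV|$. Thus, for large $\lambda$,
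\begin{equation}\label{5.2}
\sum_{|\alpha|\leq1}[\p^\alpha a]\leq C\varepsilon .
\end{equation}

After conjugation by the exponential factor in $u$, the operator $\p_t-L_a$ becomes
\[
\p_t+2\lambda\p_1-i\Delta+\lambda a_1-ia_1\p_1 .
\]
The factor $\phi$ is annihilated by $\p_t+2\lambda\p_1$, and each of its $x$-derivatives gains $\ell^{-1}$. On its support, $\lambda a_1=-V(t,x_2)+O(\ell/\lambda)$. The equation for $v$ therefore gives
\[
\sup_{0\leq t\leq3}\norm{(\p_t-L_a)u(t)}=O(\lambda^{-1/2}).
\]
Finally $\norm{u(0)}=1$, and periodicity gives $\norm{u(3)}\to\norm{v(3)}_\sharp\geq\varepsilon^{-1}$ as $\lambda\to\infty$.

We now take $\varepsilon=2^{-j}$, $j\geq1$, and choose $\lambda$ large for each $j$. We obtain forms $a^{(j)}$ satisfying \eqref{5.2} and $\|a^{(j)}\|_{C^j}\leq2^{-j}$, and functions $u_j$ such that
\begin{equation}\label{5.3}
\norm{u_j(0)}=1,\qquad\int_0^3\norm{(\p_t-L_{a^{(j)}})u_j}dt\leq1,\qquad\norm{u_j(3)}\geq2^{j-1}.
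\end{equation}
For $0\leq t\leq3$, both $a^{(j)}$ and $u_j(t)$ are supported in a fixed ball. Translate the pairs so that these balls are disjoint, and set $b=\sum_ja^{(j)}$. Then $b\in\B$, and $[\p^\alpha b]<\infty$ for $|\alpha|\leq1$. Moreover $L_bu_j=L_{a^{(j)}}u_j$ for $0\leq t\leq3$.

Suppose that \eqref{1.1} were well posed for some $c\in\B$. By \eqref{1.4} with $T=3$ and Gronwall's lemma, we would have
\[
\norm{u_j(3)}\leq C\Big(\norm{u_j(0)}+\int_0^3\norm{(\p_t-L_b)u_j}dt\Big)
\]
with $C$ independent of $j$. This contradicts \eqref{5.3}. \qed

\appendix
\section{The Cauchy problem with a smooth ray transform}

The formal adjoint of $P$ is
\[
P^*=i\p_t+\Delta-\overline b\cdot\nabla+\overline c-\operatorname{div}\overline b .
\]

\begin{lemma}\label{LA.1}
Assume that, for all $t_0\in[-T,T]$ and $g\in H^2$, the equation $P^*v=0$ has a solution $v\in C([-T,T];H^2)$ with $v(t_0)=g$. Then \eqref{1.1} has at most one solution in $C([-T,T];L^2)$.
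\end{lemma}

\begin{proof}
Let $Pu=0$ and $u(0)=0$. The equations show that $u$ is of class $C^1$ with values in $H^{-2}$, and $v$ is of class $C^1$ with values in $L^2$. Hence $(u(t),v(t))$ is differentiable, and its derivative vanishes. It follows that $(u(t_0),g)=0$ for all $t_0$ and $g$.
\end{proof}

The next lemma follows Mizohata's argument \cite{M81,M85}.

\begin{lemma}\label{LA.2}
Let $a\in\B$ satisfy $[\re a]<\infty$ and $[\p^\alpha a]<\infty$ for all $|\alpha|\geq1$. Then the equation $\p_tu=L_au$ defines a strongly continuous group on each $H^m$, $m\geq0$. Every solution in $C([-T,T];L^2)$ of $(\p_t-L_a)u=F$, with $F\in C([-T,T];L^2)$, is given by Duhamel's formula.
\end{lemma}

\begin{proof}
Let $c\in\B$. By Lemma \ref{L2.2}, the symbols $e^{\Phi_a}$ and $(q_a-ic)e^{\Phi_a}$ have bounded derivatives of all orders in $(x,\xi)$, locally uniformly in $t$. By the Calder\'on--Vaillancourt theorem, the families
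\[
W=\W[e^{\Phi_a}],\qquad E=\W[(q_a-ic)e^{\Phi_a}]
\]
are locally bounded on each $H^m$. They are continuous in $t$ on Schwartz functions, hence strongly continuous. By \eqref{3.2}, $(\p_t-L_a-ic)W=E$ and $W(0)=\mathrm{Id}$.

Given $u_0\in H^m$ and $F\in C([-T,T];H^m)$, we solve the Volterra equation
\[
g(t)+\int_0^tE(t-r)g(r)\,dr=F(t)-E(t)u_0
\]
by iteration in $C([-T,T];H^m)$. Then $u(t)=W(t)u_0+\int_0^tW(t-r)g(r)\,dr$ solves $(\p_t-L_a-ic)u=F$ with $u(0)=u_0$, and depends continuously on the data.

The form $-\overline a$ satisfies the same hypotheses as $a$. The construction therefore applies to the adjoint equation, and Lemma \ref{LA.1} gives uniqueness. For $c=0$, uniqueness and invariance under time translation imply the group property and Duhamel's formula.
\end{proof}

\end{document}
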